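# Connection Problems with Hard Capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two problems that ask for a cheap forest in which every component has enough supply for its demand. In the *Airport and Railway* problem, $n$ cities in a metric space must be partitioned into trees of at most $U$ cities, and an airport must be opened in each tree. We pay for the trees and for the airports, whose costs vary from city to city. In the *Generalized Point-to-Point Connection* problem, the vertices of a graph carry positive and negative charges, and every component must have non-negative total charge.

To our knowledge, the best previous guarantee for each problem was $O(\log n)$. We give deterministic polynomial time constant approximations for both, without violating any capacity. For the second problem the factor is $8$ when the charges are polynomially bounded, and $40/3$ in general. Both algorithms come from one rounding scheme, which builds on the heavy/light rounding that Bandyapadhyay, Bhowmick, Inamdar and Varadarajan developed for capacitated covering by balls.

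## 1 Introduction

An instance of the *Airport and Railway* (AR) problem consists of a set $V$ of $n$ cities with a metric $d$, an opening cost $f_v\ge 0$ for each city, and an integer *capacity* $U$. A solution partitions $V$ into parts of at most $U$ cities. In each part it chooses a spanning tree and one city as the airport. Its cost is the total length of the trees plus the opening costs of the airports.

When $U=\infty$, this is a minimum spanning tree problem. The capacitated problem was introduced by Adamaszek, Antoniadis and Mömke [1]. Adamaszek et al. [2] gave an $O(1/\epsilon)$-approximation that allows $(1+\epsilon)U$ cities in a part. Without such a violation, Salavatipour and Tian [21] obtained a factor of $2$ for equal opening costs and $O(\log n)$ for arbitrary ones. They also obtained constant factors in quasi-polynomial time for planar and doubling metrics.

The difficulty is that a region with a few cities too many may have to collect small amounts of spare capacity from many airports, in competition with other regions. The *Generalized Point-to-Point Connection* (GP2P) problem isolates this difficulty. We are given a graph $G=(V,E)$ with edge lengths $d\ge0$ and an integer charge $b_v$ on each vertex. We seek a shortest edge set $F$ such that every component of $(V,F)$ has non-negative total charge.

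When the charges sum to zero, GP2P contains Steiner Forest, and Goemans and Williamson [12] give a $2$-approximation. With a single negative vertex it is the weighted version of $k$-MST. For the general problem, Hajiaghayi et al. [15] gave an $O(\log n)$-approximation. Friggstad, Salavatipour and Sun [9] achieved this factor in polynomial time for arbitrary charges, and gave constant factors in special cases. Nutov [17] gave a deterministic $O(\log n)$-approximation. These works leave open whether AR and GP2P admit constant approximations.

**Related Work.** Facility location with hard capacities has constant approximations [3, 18], but there each client pays for its own connection. Ravi and Sinha [20] treat shared connections of bounded capacity, with uncapacitated facilities.

Bandyapadhyay et al. [4] study covering by balls with hard capacities. They first split an LP solution into heavy balls, which are bought outright, and light balls, which have only a small share of any point. They then open light balls greedily and record the capacity that this releases as credit. Once enough credit has accumulated, nearby light balls are absorbed instead of opened.

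We generate inequalities only when rounding fails, following [3, 7]. Dai and Li [8] derive such inequalities from approximately solved local instances, in their bi-criteria algorithms for capacitated $k$-median. Our inequalities also come from local instances.

### 1.1 Our Results and Contributions

- We give an $O(1)$-approximation for AR with arbitrary metrics and opening costs (Theorem 1). The constant is large, and we have not tried to optimize it.
- We give an $8$-approximation for GP2P with polynomially bounded charges, and a $40/3$-approximation for arbitrary charges (Theorem 2).

We use the idea of [4] at two levels. Globally, we call a vertex set *light* if little LP mass leaves it. Paying for the heavy sets produces a laminar family of light sets, each with a connected *core*. We serve the cores from the inside out. The LP leaves every light set almost isolated, so it can pay for all these local solutions at once, however deep the family is.

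Locally, serving a core is a weighted $k$-MST problem in the case of GP2P. For AR we must also keep the airports close to the cities they serve. We do so by a second heavy/light split and an adaptation of the credit argument of [4].

Section 2 describes the relaxation, and Section 3 gives the scheme and its two applications.

## 2 LP Relaxation

All input numbers are integers, and for AR the graph $G$ is complete. For a vector $p$ we write $p(X)=\sum_{i\in X}p_i$, and $|p|$ for the sum of all its entries. The indicator vector of $X$ is $\mathbf 1_X$. The set of edges leaving $X$ is $\delta(X)$, and $F[X]$ is the set of edges of $F$ inside $X$.

Fix an integer $B\ge0$. Let $\mathcal P_B$ be the convex hull of the incidence vectors of the edge sets of solutions of cost at most $B$. Every $x\in\mathcal P_B$ satisfies
$$d\cdot x\le B,\qquad 0\le x\le 1. \tag{LP}$$
A *$\gamma$-rounding procedure* is a polynomial time algorithm that receives $B$ and a rational solution $x$ of (LP). It returns either a solution of cost at most $\gamma B$, or an inequality that is valid for $\mathcal P_B$ and violated by $x$. The encoding length of the inequality must be polynomial in that of the instance and $B$.

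**Lemma 1.** *A $\gamma$-rounding procedure yields a polynomial time $\gamma$-approximation.*

*Proof.* Given a separation oracle for a $0/1$ polytope, the ellipsoid method finds a point in it, or shows that it is empty, in oracle-polynomial time [13]. Run it on $\mathcal P_B$. Answer each query with a violated constraint of (LP) or by calling the procedure, and stop if the procedure returns a solution. On a point of $\mathcal P_B$ the procedure must return a solution. So we either obtain a solution of cost at most $\gamma B$ or learn that $OPT>B$. Binary search on $B$ completes the proof. ∎

We need two known results. In the *quota problem* we are given a graph with edge lengths, non-negative integer vertex weights, a root $r$ and a quota $D$. We seek a shortest tree that contains $r$ and has weight at least $D$.

**Fact 1** (Garg [11], with the reduction to $k$-MST in [16]). *The quota problem with polynomially bounded weights has a polynomial time $2$-approximation.*

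**Fact 2.** *Let $\xi\ge0$ and $y\in[0,1]^V$ be rational, with $\xi(\delta(X))\ge y_v$ whenever $v\in X\subseteq V\setminus\{r\}$. The following can be computed in polynomial time.*

*(a) [12] For any $\theta>0$, a tree of length at most $(2/\theta)\,d\cdot\xi$ that contains $r$ and every $v$ with $y_v\ge\theta$.*

*(b) [5, 19] An explicit distribution on trees containing $r$, in which each vertex $v$ appears with probability at least $y_v$ and each edge $e$ with probability at most $2\xi_e$.*

Part (b) is the arborescence packing theorem of [5], in the weighted form of [19], applied with capacity $\xi_e$ on both orientations of each edge $e$.

## 3 The Algorithmic Framework

A rounding procedure has a Preprocessing step, which is the same for both problems, and a Main Rounding step. We present both for AR and then give the simpler Main Rounding for GP2P.

### 3.1 The Algorithm for the AR Problem

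We may assume $2\le U\le n$. For $q\in\mathbb R^V$ whose entries sum to zero, let $\|q\|$ be the minimum cost, under $d$, of a flow with net outflow $q$. This is symmetric and subadditive. If $p,q\ge0$ and $|p|=|q|$, then by the triangle inequality $\|p-q\|$ is the cost of a cheapest transportation plan from $p$ to $q$. Keeping only part of such a plan gives the following.

**Observation 1.** *If $p,q\ge0$, $|p|=|q|$ and $0\le q'\le q$, then there is $0\le p'\le p$ with $|p'|=|q'|$ and $\|p'-q'\|\le\|p-q\|$. If $p,q,q'$ are integral, $p'$ can be chosen integral.*

A *pooled solution* is an edge set $J$ with a load vector $\ell\in\{0,\dots,U\}^V$ such that $\ell(C)=|C|$ for every component $C$ of $(V,J)$. Its cost is
$$f(\operatorname{supp}\ell)+d(J)+\|\ell-\mathbf 1_V\|/U .$$
Tour partitioning, in the manner of [14], shows that it suffices to find a cheap pooled solution.

**Lemma 2.** *A pooled solution can be converted in polynomial time into an AR solution of at most $5$ times its cost.*

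*Proof.* Open the airports $A=\operatorname{supp}\ell$, and call the other cities clients. Put $Q=U-1$, $p=\ell-\mathbf 1_A$ and $q=\mathbf 1_{V\setminus A}$. Then $0\le p\le Q$ and $p-q=\ell-\mathbf 1_V$.

For each component $C$, take a Hamiltonian path of $C$ of length at most $2d(J[C])$. Write $p(C)=q(C)=mQ+t$ with $0\le t<Q$. Along the path, mark every $Q$-th client, and mark each airport at which the running sum of $p$ reaches or passes a new positive multiple of $Q$. This marks $m$ clients and $m$ airports.

Let $p'$ equal $Q$ on the marked airports and $q'$ equal $Q$ on the marked clients, both being zero elsewhere. Over any prefix of the path, the sums of $p-p'$ and of $q-q'$ lie in $[0,Q)$. Over the whole path both equal $t$. So their difference can be routed along the path with at most $Q$ units on each edge. Summing over the components,
$$\|p'-q'\|\le\|\ell-\mathbf 1_V\|+2Q\,d(J).$$
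Hence the marked clients can be perfectly matched to the marked airports with total length at most $\|\ell-\mathbf 1_V\|/Q+2d(J)$.

Each marked client ends a run of $Q$ consecutive clients. Join the run by a path and attach it to the matched airport. If $t>0$, then $C$ has more than $m$ airports. In that case join its last $t$ clients by a path, and attach this to an unmarked airport of $C$ by an edge of length at most $d(J[C])$. The remaining airports form singleton parts.

The paths have total length at most $2d(J)$. The total cost is thus at most $f(A)+5d(J)+\|\ell-\mathbf 1_V\|/Q$, and $Q\ge U/2$. ∎

#### 3.1.1 The Preprocessing Step

In a laminar family $\mathcal L$, the *core* $K_S$ of a set $S$ consists of the vertices of $S$ that lie in no smaller member of $\mathcal L$. The next lemma holds in any graph. Its proof is the growing and pruning procedure of [12], which was used for clustering in [6]. Here $x$ decides which sets grow.

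**Lemma 3.** *Given $x\ge0$ and $0<\alpha<1$, one can compute in polynomial time a forest $H$ and a laminar family $\mathcal L$ covering $V$ with the following properties.*

1. *For every $S\in\mathcal L$, the graph $G[S]$ is connected and $x(\delta(S))\le\alpha$.*
2. *The cores of $\mathcal L$ are exactly the components of $(V,H)$.*
3. *$d(H)\le(2/\alpha)\,d\cdot x$.*

*Proof.* Call a set $C$ *heavy* if $x(\delta(C))>\alpha$, and *light* otherwise. We maintain a partition of $V$ into clusters, initially singletons. Each cluster $C$ has a variable $z_C$ that starts at zero.

While some current cluster is heavy, raise the variables of all current heavy clusters at the same rate, until an edge $e$ leaving one of them satisfies $\sum_{C:\,e\in\delta(C)}z_C=d_e$. The sum is over all clusters formed so far. Add one such edge to $H$ and merge the two clusters that it joins. The clusters ever formed make up a laminar family, and each spans a subtree of $H$.

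Next, while some light cluster, formed at any time, has exactly one edge of $H$ leaving it, delete that edge. Let $\mathcal L$ consist of the light clusters that no remaining edge leaves. It includes the final clusters, so it covers $V$. Property 1 is immediate.

For property 2, note that no remaining edge leaves a core. Cores are non-empty: every merge involves a heavy cluster, so from any $S\in\mathcal L$ we can descend through heavy clusters to a vertex of $K_S$.

Now let $u,v\in K_S$, and consider the path between them before the deletions. It lies in $S$. Suppose that some edge of this path is deleted, and consider the first such deletion. That edge was the only one leaving some light cluster $R$. Then $R\in\mathcal L$, and $R\subsetneq S$ by laminarity, so $u,v\notin R$. The path therefore had at least two edges leaving $R$, a contradiction.

For property 3, consider any moment of the growth, and contract the clusters of that moment in the final $H$. The result is a forest in which no light cluster has degree one. So the heavy clusters have average degree at most two, and
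$$d(H)=\sum_C z_C\,|H\cap\delta(C)|\le2\sum_Cz_C .$$
Only heavy clusters have $z_C>0$, and $\sum_{C:\,e\in\delta(C)}z_C\le d_e$ for every edge. Thus $\alpha\sum_Cz_C\le\sum_Cz_C\,x(\delta(C))\le d\cdot x$. ∎

For AR we take $\alpha=1/120$. We write $h_S=d(H[K_S])$, so that $\sum_Sh_S=d(H)\le240B$.

#### 3.1.2 The Main Rounding Step

We process the sets $S\in\mathcal L$ in order of increasing size. For each we compute a load vector $\ell^S$ and an edge set $T_S$, both confined to $S$. When $S$ is reached, the *available capacity* of $v\in S$ is
$$u_v=U-\sum_{R\in\mathcal L,\ R\subsetneq S}\ell^R_v .$$
A *local solution* for $S$ is an integer vector $0\le\ell\le u$ on $S$ with $|\ell|=|K_S|$, together with a set $T$ of edges inside $S$ that joins each city of $\operatorname{supp}\ell$ to some city of $K_S$. Its cost is
$$f(\operatorname{supp}\ell)+d(T)+\|\ell-\mathbf 1_{K_S}\|/U .$$
A local solution exists, because $u_v=U$ on $K_S$. Let $\mathrm{opt}_S$ be the minimum cost. Let $a_S$ be the cost of the local solution $(\ell^S,T_S)$ computed as follows. Write $K=K_S$ and fix $r\in K$.

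**1. Heavy Cities.** Compute an optimal solution of the following LP on $S$, where $\bar\ell_v$ stands for $u_vy_v$:
$$\begin{aligned}\text{minimize}\quad&d\cdot\xi+f\cdot y+\|\bar\ell-\mathbf 1_K\|/U\\ \text{s.t.}\quad&\xi(\delta(X))\ge y_v\qquad\forall\, v\in X\subseteq S\setminus\{r\},\\ &|\bar\ell|=|K|,\qquad \xi\ge0,\qquad 0\le y\le1 .\end{aligned}$$
With flow variables this LP has polynomial size. A city is *heavy* if $y_v>1/4$, and *light* otherwise. Open all heavy cities, and join them to $r$ using Fact 2(a).

**2. Formation of Bundles.** Apply Fact 2(b). In each tree select a set of light cities, so that each light $v$ is selected with probability exactly $y_v$. This requires splitting at most one tree into two copies for each city.

For each tree, shortcut an Euler tour to a path through its selected cities. List $u_v$ units for each city $v$ in path order, and cut the list into blocks of $U$ units. Discard the last block if it is incomplete. We call the remaining blocks *bundles*. A bundle $P$ has:

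- a vector $\sigma_P\le u$ counting its units at each city, so $|\sigma_P|=U$;
- a *weight* $\lambda_P$, the probability of its tree;
- an *anchor* $k_P$, a city of $K$ nearest to $\operatorname{supp}\sigma_P$;
- a *price* $w_P$, the sum of $f(\operatorname{supp}\sigma_P)$, the length of its subpath, and the distance from $\operatorname{supp}\sigma_P$ to $k_P$.

Paying $w_P$ opens the cities of $P$ and joins them to $K$. Each of them is within distance $w_P$ of $k_P$.

**3. Formation of Groups.** Take a Hamiltonian path of $K$ of length at most $2h_S$, and order the bundles by their anchors along it. Cut this sequence into *groups* of weight exactly one, splitting a bundle into two copies where necessary. Discard the last group if it is incomplete. For a group $g$, let
$$\mu_g=\sum_{P\in g}\lambda_P\sigma_P,\qquad w_g=\sum_{P\in g}\lambda_Pw_P ,$$
and let $s_g$ be the length of the subpath from its first anchor to its last. Note that $|\mu_g|=U$.

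**4. Opening of Light Cities.** Let $\mathcal O$, initially empty, be the set of cities opened in this stage. The *credit* of a group $g$ is $\mu_g(\mathcal O)$. Process the groups in any order. For group $g$, start with the vector $\phi_g=0$. While $\mu_g(\mathcal O)<U/2$ and $|\phi_g|<2U$, do the following.

- Among the bundles $P\in g$ with $\sigma_P(S\setminus\mathcal O)>0$, choose one minimizing $w_P/\sigma_P(S\setminus\mathcal O)$, and pay its price.
- Add to $\phi_g$ the restriction of $\sigma_P$ to $S\setminus\mathcal O$. Then add the cities of $P$ to $\mathcal O$.

**5. Completion.** Attach to each $v\in S$ a pendant vertex of weight $u_v$ by an edge of length $f_v$. The cities have weight zero. Apply Fact 1 with root $r$ and quota $|K|$. This opens a set $A_0$ with $u(A_0)\ge|K|$ and joins it to $r$.

Let $T_S$ consist of all edges between cities bought in these stages. By a minimum cost flow, choose $\ell^S$ to minimize $\|\ell-\mathbf 1_K\|$ over the integer vectors $0\le\ell\le u$ that are supported on the opened cities and have $|\ell|=|K|$.

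After all sets are processed, let $J=H\cup\bigcup_ST_S$ and $\ell=\sum_S\ell^S$. The sets containing a city form a chain, so $\ell\le U$. Each $\ell^S-\mathbf 1_{K_S}$ sums to zero and is supported in one component of $J$. Thus $(J,\ell)$ is a pooled solution of cost at most $d(H)+\sum_Sa_S$.

#### 3.1.3 The Analysis of the Rounding Algorithm

We first fix $S$ and compare $a_S$ with $Z=\mathrm{opt}_S+h_S$. We then bound the sum over all $S$.

**Lemma 4.** *The local LP has value at most $Z$. Moreover, $\sum_gw_g\le4Z$ and $\sum_gs_g\le2Z$. On the light cities, $\bar\ell-\sum_g\mu_g$ is non-negative and has total at most $2U$.*

*Proof.* Take an optimal local solution $(\ell,T)$. Let $\xi$ be the incidence vector of $T\cup H[K]$, and let $y_v=\ell_v/u_v$, or zero if $u_v=0$. This is feasible and has value at most $Z$.

The subpaths of the bundles of one tree are edge-disjoint. So their lengths contribute at most $4\,d\cdot\xi$ to $\sum_P\lambda_Pw_P$. Since $u_v\le U$, a city lies in at most two bundles of a tree, so the opening costs contribute at most $2f\cdot y$. We also have $\sum_P\lambda_P\sigma_P\le\bar\ell$. The distances to the anchors therefore contribute at most
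$$\sum_P\lambda_P\sum_v\frac{\sigma_P(v)}U\,d(v,K)\le\frac1U\sum_v\bar\ell_v\,d(v,K)\le\frac{\|\bar\ell-\mathbf 1_K\|}U .$$
Hence $\sum_gw_g\le4Z$. The subpaths of the groups are edge-disjoint, so $\sum_gs_g\le2h_S\le2Z$.

Before anything is discarded, the weighted blocks add up to $\bar\ell$ on the light cities. Stages 2 and 3 each discard a total of at most $U$. ∎

The next lemma is the credit argument. Half the capacity of an opened light city goes to the group that opened it. Because the city is light, the other half covers twice the credit that it gives to all groups together.

**Lemma 5.** *Group $g$ pays at most $6w_g$ in Stage 4. There are vectors $\nu_g\ge0$, supported on the final set $\mathcal O$, such that*
$$|\nu_g|=U,\qquad\sum_g\nu_g\le u,\qquad\|\mu_g-\nu_g\|\le3U(w_g+s_g).$$

*Proof.* In every iteration for $g$ we have
$$\sum_{P\in g}\lambda_P\,\sigma_P(S\setminus\mathcal O)=U-\mu_g(\mathcal O)>U/2 .$$
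So a bundle can be chosen, and the chosen bundle satisfies
$$w_P\le\frac{2w_g}U\,\sigma_P(S\setminus\mathcal O)\le2w_g. \tag{1}$$
Each iteration enlarges $\mathcal O$ and increases $|\phi_g|$ by at most $U$. Thus the loop ends with $|\phi_g|<3U$, and by (1) the group pays at most $6w_g$.

If the loop ends with $\mu_g(\mathcal O)\ge U/2$, let $\nu_g$ be the restriction of $\mu_g$ to the current $\mathcal O$, scaled to have total $U$. Then $\nu_g\le2\mu_g$. Otherwise let $\nu_g$ be $\phi_g$ scaled to have total $U$, so that $\nu_g\le\phi_g/2$. The vectors $\phi_g$ have disjoint supports and are bounded by $u$. For every light city $v$,
$$\sum_g\nu_g(v)\le2u_vy_v+u_v/2\le u_v .$$

Let $k$ be the first anchor of $g$. Every city of a bundle $P\in g$ is within $w_P+s_g$ of $k$. So moving $\mu_g$ to $k$ costs at most $U(w_g+s_g)$. Moving $\nu_g$ to $k$ costs at most $2U(w_g+s_g)$. This follows from $\nu_g\le2\mu_g$ in the first case and from (1) in the second. ∎

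**Lemma 6.** *The vector $\ell^S$ exists, and $a_S\le59(\mathrm{opt}_S+h_S)$.*

*Proof.* Stage 1 pays at most $8\,d\cdot\xi+4f\cdot y\le8Z$. Stage 4 pays at most $24Z$, by Lemmas 4 and 5. An optimal local solution together with $H[K]$ meets the quota in Stage 5, so that stage pays at most $2Z$.

It remains to bound the transportation cost. Let $p$ equal $\bar\ell$ on the heavy cities and $\sum_g\mu_g$ on the light ones. Define $p'$ in the same way from the $\nu_g$. Then $p\le\bar\ell$ and $p'\le u$, and $p'$ is supported on opened cities. The shortfall $\Delta=|K|-|p|=|K|-|p'|$ is at most $2U$.

By Observation 1, there is $0\le q\le\mathbf 1_K$ with $|q|=|p|$ and $\|p-q\|\le\|\bar\ell-\mathbf 1_K\|\le UZ$. Lemmas 4 and 5 give
$$\|p'-q\|\le UZ+3U(4Z+2Z)=19UZ .$$
The capacity that $p'$ leaves unused in $A_0$ is at least $|K|-|p'|=\Delta$. We use it to serve $\mathbf 1_K-q$. Every city of $A_0$ is within $2Z+h_S\le3Z$ of every city of $K$, so this costs at most $6UZ$.

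We now have a fractional load vector with transportation cost at most $25UZ$. By integrality of flows, $\ell^S$ exists and is at least as good. Hence $a_S\le(8+24+2+25)Z$. ∎

We turn to the sum over $\mathcal L$. Fix an edge set $F$. A set $S\in\mathcal L$ is *sealed* if no edge of $F$ leaves it, and *crossed* otherwise. For a sealed $S$, its *territory* $Y_S$ is $S$ minus the union of its sealed proper subsets in $\mathcal L$. Let $\mathcal C(S)$ be the family of crossed sets whose smallest sealed superset is $S$.

**Observation 2.** *The territories are pairwise disjoint, and so are the families $\mathcal C(S)$. No edge of $F$ leaves a territory. The territory $Y_S$ is the disjoint union of $K_S$ and the cores of the sets in $\mathcal C(S)$. Every $R\in\mathcal L$ with $R\subsetneq S$ that meets $Y_S$ belongs to $\mathcal C(S)$.*

*Proof.* The sets containing a vertex $v$ form a chain, which starts at the set whose core contains $v$. We have $v\in Y_S$ exactly when $S$ is the first sealed set of this chain. The two ends of an edge of $F$ lie in the same sealed sets. All the claims follow. ∎

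The smaller sets may have used up the airports that a given solution assigns to $K_S$. The next lemma shows that only crossed sets can do so, and that the harm is bounded by their own costs.

**Lemma 7.** *Let $F$ be the edge set of an AR solution, and let $S$ be sealed. Let $c_S$ be the total cost of the parts of this solution inside $Y_S$. Then*
$$\mathrm{opt}_S\le2c_S+\sum_{R\in\mathcal C(S)}(a_R+h_R).$$

*Proof.* Write $Y=Y_S$ and $K=K_S$. By Observation 2, $Y$ is a union of parts. For a part $X\subseteq Y$, let $\ell_X$ place the load $|X|$ on its airport. Routing along the tree of $X$ shows that $\|\ell_X-\mathbf 1_X\|\le U\,d(F[X])$.

Put $\ell^*=\sum_{X\subseteq Y}\ell_X$ and $\ell^\times=\sum_{R\in\mathcal C(S)}\ell^R$. By Observation 2,
$$\ell^*-\ell^\times-\mathbf 1_K=\sum_{X\subseteq Y}(\ell_X-\mathbf 1_X)-\sum_{R\in\mathcal C(S)}(\ell^R-\mathbf 1_{K_R}). \tag{2}$$
Let
$$T=F[Y]\cup\bigcup_{R\in\mathcal C(S)}\bigl(T_R\cup H[K_R]\bigr),$$
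and let $W$ be the component of $(S,\,T\cup H[K])$ that contains $K$. Then $T$ joins every city of $W$ to $K$. Each term on the right of (2) is supported either inside $W$ or outside $W$.

Let $p$ and $m$ be the positive and negative parts of the restriction of $\ell^*-\ell^\times$ to $W$. Restricting (2) to $W$ gives $|p|=|m|+|K|$ and
$$\|p-(m+\mathbf 1_K)\|\le U\,d(F[Y])+\sum_{R\in\mathcal C(S)}\|\ell^R-\mathbf 1_{K_R}\|. \tag{3}$$
By Observation 1, there is an integer vector $0\le\ell\le p$ with $|\ell|=|K|$ for which $\|\ell-\mathbf 1_K\|$ is at most the right side of (3).

If $\ell_v>0$, then $v\in W$ is an airport of the given solution and lies in $Y$. The last claim of Observation 2 gives $u_v=U-\ell^\times_v$. Hence $\ell_v\le\ell^*_v-\ell^\times_v\le u_v$, and $(\ell,T)$ is a local solution. Its opening cost is at most $c_S-d(F[Y])$. Adding $d(T)$ and $1/U$ times the right side of (3) proves the lemma. ∎

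**Lemma 8.** *Every $x'\in\mathcal P_B$ satisfies*
$$\sum_{S\in\mathcal L}a_S\bigl(1-60\,x'(\delta(S))\bigr)\le59\bigl(2B+d(H)\bigr). \tag{4}$$

*Proof.* It suffices to consider the incidence vector $x'$ of the edge set $F$ of a solution of cost at most $B$. We sum Lemmas 6 and 7 over the sealed sets. By the disjointness in Observation 2,
$$\sum_{S\text{ sealed}}a_S\le59\Bigl(2B+d(H)+\sum_{R\text{ crossed}}a_R\Bigr).$$
Add $\sum_{R\text{ crossed}}a_R$ to both sides, and use $x'(\delta(R))\ge1$ for every crossed $R$. ∎

The rounding procedure ends by testing (4) at its input $x$. If $x$ violates (4), it returns that inequality. Each $Ua_S$ is an integer whose encoding length is polynomial in that of the instance, as required.

Otherwise, since $x(\delta(S))\le1/120$ and $d(H)\le240B$, we get $\sum_Sa_S\le118\cdot242\,B$. Lemma 2 then gives an AR solution of cost at most
$$5\,(240+118\cdot242)\,B=143980\,B .$$
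By Lemma 1 we obtain the following.

**Theorem 1.** *The Airport and Railway problem, with an arbitrary metric and arbitrary opening costs, has a deterministic polynomial time $O(1)$-approximation algorithm.*

### 3.2 The Algorithm for the GP2P Problem

**Overview of the Algorithm.** Supply now moves freely within a component, so a single quota tree replaces the five stages of the Main Rounding. Suppose that the quota problem has a polynomial time $\rho$-approximation. Call a vertex set *good* if its total charge is non-negative. Call an edge set $J$ inside $S$ *feasible on $S$* if every component of $(S,J)$ is good. A disjoint union of good sets is good, so adding edges preserves feasibility.

We apply Lemma 3 to $x$. If some $S\in\mathcal L$ is not good, then every solution has an edge leaving $S$, and we return the violated inequality $x(\delta(S))\ge1$.

Otherwise we process $\mathcal L$ in order of increasing size, and build an edge set $J_S$ that is feasible on $S$. Let
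$$J_S^-=H[K_S]\cup\bigcup_{R\in\mathcal L,\ R\subsetneq S}J_R .$$
Every component of $(S,J_S^-)$ other than $K_S$ is good. If $K_S$ is good too, let $T_S=\emptyset$.

If it is not, contract these components in $G[S]$. Take $K_S$ as the root, with weight zero, and give every other vertex its charge as its weight. Let $T_S$ be a $\rho$-approximate tree for the quota $-b(K_S)$. Such a tree exists, because $G[S]$ is connected and $S$ is good.

In both cases $J_S=J_S^-\cup T_S$ is feasible on $S$. Put $a_S=d(T_S)$. The union of the sets $J_S$ is a solution of cost at most $d(H)+\sum_Sa_S$.

**Lemma 9.** *Every $x'\in\mathcal P_B$ satisfies*
$$\sum_{S\in\mathcal L}a_S\bigl(1-x'(\delta(S))\bigr)\le\rho B. \tag{5}$$

*Proof.* It suffices to consider the incidence vector $x'$ of a solution $F$ with $d(F)\le B$. Let $S$ be sealed. It is the disjoint union of $Y_S$ and its maximal sealed proper subsets $R_1,\dots,R_t$.

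No edge of $F$ leaves $Y_S$, so $F[Y_S]$ is feasible on $Y_S$. Also, $J_{R_i}\subseteq J_S^-$ is feasible on $R_i$. Hence $F[Y_S]\cup J_S^-$ is feasible on $S$. So if a quota problem was solved for $S$, then $F[Y_S]$ contains a solution of it. In either case $a_S\le\rho\,d(F[Y_S])$.

The territories are disjoint, so the sealed sets contribute at most $\rho B$ to the left side of (5). The terms of the crossed sets are non-positive. ∎

If $x$ violates (5), we return it. Otherwise $\sum_Sa_S\le\rho B/(1-\alpha)$, and our solution costs at most
$$\Bigl(\frac2\alpha+\frac\rho{1-\alpha}\Bigr)B .$$
For polynomially bounded charges, Fact 1 gives $\rho=2$, and we take $\alpha=1/2$. For arbitrary charges, Appendix A gives $\rho=5$, and we take $\alpha=2/5$. Lemma 1 now yields our second result.

**Theorem 2.** *The Generalized Point-to-Point Connection problem has a deterministic polynomial time $40/3$-approximation algorithm. If the charges are polynomially bounded, it has an $8$-approximation algorithm.*

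**Remark.** The proof applies to any polynomial time testable notion of a good set that is closed under disjoint unions. Suppose that, in every induced subgraph, an edge set with just one component that is not good can be completed within a factor $\rho$ of the cheapest completion. Then $\alpha=1/2$ gives a $(4+2\rho)$-approximation for the whole problem. The corresponding reduction in [17] loses a logarithmic factor.

## A The Quota Problem with Arbitrary Weights

The following is a version of Garg's $5$-approximation for $k$-MST [10]. We include it to show that the running time is polynomial when the weights are written in binary.

**Lemma 10.** *The quota problem has a polynomial time $5$-approximation.*

*Proof.* Let $w$ denote the weights. By trying all possibilities, we may assume that we know the largest distance $L\le OPT$ from $r$ to a vertex of an optimal tree. Set the weights of all farther vertices to zero.

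Minimize $d\cdot\xi$ subject to the constraints of Fact 2 and $w\cdot y\ge D$. The value is at most $OPT$. Fact 2(b) gives a distribution on trees with expected length at most $2\,OPT$ and expected weight at least $D$. By passing to a basic solution, we may assume that it uses at most two trees. If all of them meet the quota, return the shortest.

Otherwise there are trees $T_1,T_2$, with probabilities $1-p$ and $p$, such that
$$w(T_1)<D\le(1-p)\,w(T_1)+p\,w(T_2).$$
If $p\ge1/2$, return $T_2$, whose length is at most $4\,OPT$.

Suppose $p<1/2$. The vertices of $T_2$ outside $T_1$ have weight $W\ge w(T_2)-w(T_1)$, so $pW\ge D-w(T_1)$. View an Euler tour of $T_2$ as a circle, with each of these vertices placed at one of its visits. By averaging, some arc of length $2p\,d(T_2)$ contains weight at least $pW$. We may take it to start at a vertex of positive weight, so it can be found by enumeration.

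Add to $T_1$ the edges lying within this arc, and a shortest path from $r$ to its first vertex. The result meets the quota. Since $2(1-p)>1$, its length is at most
$$d(T_1)+2p\,d(T_2)+L\le2\bigl((1-p)\,d(T_1)+p\,d(T_2)\bigr)+OPT\le5\,OPT.\qquad∎$$
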